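# OBSTRUCTIONS to DEFORMING FIBRATIONS of SPHERES by GREAT CIRCLES

Claude

*Autonomous unpublished manuscript*

Gluck and Warner showed in 1983 that the great circle fibrations of $S^3$ can be deformed, all at once, to Hopf fibrations. Cahn, Gluck and Nuchi proved an infinitesimal version of this on every odd-dimensional sphere and left the global statement open. We show that the global statement is false on $S^7$ and on every odd-dimensional sphere from $S^{11}$ on. The failure appears in infinitely many homotopy groups and at every odd prime. Only $S^5$ and $S^9$ are left undecided.

# INTRODUCTION

Let $\mathcal F_n$ be the space of smooth fibrations of $S^{2n+1}$ by oriented great circles, with the $C^\infty$ topology on their unit tangent fields. Let $\mathcal H_n=O(2n+2)/U(n+1)$ be the subspace of Hopf fibrations.

According to Cahn, Gluck and Nuchi [2015], the difference between these spaces can be deformed away if one looks only at the first-order behavior along one fibre. We compare two fibres, and find a difference which cannot be deformed away.

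**THEOREM A. If $n=3$ or $n\ge5$, then $\mathcal F_n$ does not deformation retract to $\mathcal H_n$. The two spaces are not even homotopy equivalent.**

**THEOREM B. Let $n=3$ or $n\ge 5$, and let $p$ be an odd prime. There is a constant $C$ such that among any $C$ consecutive integers $i\ge3$ there is one for which multiplication by $p$ on $\pi_i(\mathcal F_n,\mathcal H_n)$ is not bijective. In particular, infinitely many of these groups are nonzero.**

We do not settle the cases $n=2$ and $n=4$.

Four propositions lead to these theorems. The first is a test which Hopf fibrations always pass, and which every fibration passes on nearby fibres. For distinct fibres $P$ and $P'$, viewed as oriented 2-planes, let
$$\zeta:P'\to P^\perp$$
be orthogonal projection. It is nonzero. We make $P'$ a complex line by rotation through $90^\circ$.

**PROPOSITION 1. Each fibre $P$ of $F\in\mathcal F_n$ determines a linear complex structure $J_P$ on $P^\perp$, continuously and $O(2n+2)$-equivariantly in $(F,P)$. If $F$ is a Hopf fibration, then $\zeta$ is complex linear. For arbitrary $F$, the map $\zeta$ is not conjugate linear when $P'$ is close enough to $P$, uniformly for $F$ in a compact set.**

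The second supplies fibrations on which to run the test. Put $r=n-3$ and write
$$V=\mathbb R^{2n+2}=\mathbb H\oplus\mathbb H\oplus\mathbb C^r,\qquad x=(a,b,w).$$
Let $H_0$ be the Hopf fibration of the complex structure $J_0x=(ai,bi,iw)$. For a unit quaternion $q$, put $x\cdot q=(aq,bq,w)$. Call a smooth map $g:S^{2n+1}\to S^3$ ***invariant*** if
$$g(aq,bq,e^{i\theta}w)=g(a,b,w)\quad\text{for all } q \text{ and } \theta.$$
Such a map has a constant value $g(P)$ on each fibre $P$ of $H_0$.

**PROPOSITION 2. If $g$ is invariant, the circles $P\cdot g(P)^{-1}$, for $P$ in $H_0$, form a smooth great circle fibration $F_g$. The isometry $x\mapsto x\cdot g(P)^{-1}$ pulls the complex structure of Proposition 1 back to one on $P^\perp$ which is joined to $J_0$ by a straight segment of complex structures.**

The third is algebraic. On $\Lambda=\mathbb F_p[[\xi_1,\dots,\xi_m]]$, let $\psi^\ell$ be the substitution $1+\xi_i\mapsto(1+\xi_i)^\ell$. Throughout, $\ell$ ranges over the positive integers congruent to $1$ modulo $p$.

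**PROPOSITION 3. An element of the fraction field of $\Lambda$ which is fixed by every $\psi^\ell$ lies in $\mathbb F_p$.**

The fourth assembles the $F_g$ into a family. Suppose that $G\subset O(2n+2)$ is a torus and that a principal $G$-bundle over $B$ is given. For a map $Z\to B$, a ***family over $Z$*** is a section of the pullback to $Z$ of the associated bundle with fibre $\mathcal F_n$. Thus the spheres being fibred form a possibly nontrivial bundle.

**PROPOSITION 4. Let $n=3$ or $n\ge5$, and let $p$ be an odd prime. There are a torus $G$, a principal $G$-bundle over a simply connected closed manifold $B$, and a constant $C_0$ with the following property. For every sufficiently large multiple $k$ of $p-1$, there is a bundle $Z\to B$ with a section $B\subset Z$ such that:**

**(1) up to homotopy, $Z$ is obtained from $B$ by attaching finitely many cells whose dimensions are within $C_0$ of $2k$, and $H_*(Z,B)$ is a finite $p$-group;**

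**(2) some family over $Z$ consists of Hopf fibrations over $B$, but cannot be deformed, relative to $B$, to a family of Hopf fibrations.**

# BACKGROUND

## Earlier work on the deformation problem.

Gluck and Warner [1983] described the great circle fibrations of $S^3$ by distance-decreasing maps between two-spheres, and obtained their deformation retraction from this description.

In higher dimensions, McKay [2004] attached an osculating complex structure to each fibre. This is our $J_P$. Cahn, Gluck and Nuchi [2015] used his construction to retract the space of tangent planes to base spaces, at a given fibre, onto the subspace coming from Hopf fibrations. Harrison [2022] approached the global problem through fibrations of Euclidean space by skew lines, and Yu [2026] extended other parts of the work of Gluck and Warner.

We make no use of the assertion that all smooth great circle fibrations are smoothly equivalent to a Hopf fibration. The revised version of McKay [2004] discusses its status.

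## What we use from Cahn, Gluck and Nuchi.

The base space $M_F$ of $F\in\mathcal F_n$ is a smooth closed submanifold of the Grassmannian of oriented 2-planes. Let $X$ be the unit tangent field of $F$, and let $e_1$, $e_2=X(e_1)$ be a frame of the fibre $P$. Define $T:P^\perp\to P^\perp$ by letting $Tv$ be the component in $P^\perp$ of the derivative $D_vX$ at $e_1$.

The following facts are contained in their Propositions 1, 2 and 3 and the accompanying lemmas.

**(a)** The tangent plane $T_PM_F\subset \mathrm{Hom}(P,P^\perp)$ consists of the maps $e_1\mapsto v$, $e_2\mapsto Tv$. The map $T$ has no real eigenvalues.

**(b)** Let $J_T$ act as $i$ on the generalized eigenspaces of $T$ for the upper half plane, and as $-i$ on the others. Then $J_T$ is a real linear complex structure depending continuously on $T$, and $(1-t)T+tJ_T$ has no real eigenvalues for $0\le t\le1$. This is due to McKay.

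**(c)** The linear complex structures on $\mathbb R^{2n}$ retract $O(2n)$-equivariantly onto the orthogonal ones.

We also note that if $F'$ is close to $F$, then $M_{F'}$ is $C^1$-close to $M_F$, and nearest point projection identifies the two. So the base spaces of a continuous family of fibrations form a fibre bundle.

## Ideas borrowed from elsewhere.

Moving each orbit of a group by an element which depends on the orbit is a known way to produce exotic diffeomorphisms; see Durán, Mendoza and Rigas [2004]. Crowley and Schick [2013] used periodic families of maps between spheres to obtain infinitely many nonzero homotopy groups of spaces of diffeomorphisms and of metrics. Reading congruences off the invariant two-spheres of a torus action goes back to Chang and Skjelbred [1974] and to Goresky, Kottwitz and MacPherson [1998].

# PROOF OF PROPOSITION 1

Put $J_P=J_T$. Rotating the frame of $P$ through the angle $\theta$ replaces $T$ by
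$$(\cos\theta\;T-\sin\theta)(\sin\theta\;T+\cos\theta)^{-1}.$$
This Möbius transformation preserves the upper half plane, so $J_T$ does not change. Equivariance is clear, and continuity follows from (b).

For the Hopf fibration of an orthogonal complex structure $J$, we have $J_P=T=J|_{P^\perp}$. Projection to $P^\perp$ commutes with $J$, so $\zeta$ is complex linear.

Now let $F$ be arbitrary and let $P'\neq P$ be close to $P$. Write a unit vector of $P'$ as $x=ce_1+v$, with $c>0$, $e_1$ a unit vector of $P$, and $v\in P^\perp$ small and nonzero. Taylor's theorem gives
$$\zeta(x)=v,\qquad \zeta(X(x))=Tv+O(|v|^2).$$
If $\zeta$ were conjugate linear, we would have $(T+J_T)v=O(|v|^2)$. But $T+J_T$ is invertible by (b), so this is impossible for small $v$.

The error term and the norm of $(T+J_T)^{-1}$ have uniform bounds when $F$ ranges over a compact set. This proves Proposition 1.

# PROOF OF PROPOSITION 2

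By invariance, the map $x\mapsto x\cdot g(x)^{-1}$ has the smooth inverse $x\mapsto x\cdot g(x)$. On each fibre of $H_0$ it agrees with an isometry. It therefore carries $H_0$ to a smooth fibration $F_g$ by great circles.

For a unit imaginary quaternion $q$, put $J_q(a,b,w)=(aq,bq,iw)$. The unit tangent field of $F_g$ is
$$X(x)=J_{q(x)}\,x,\qquad q=g\,i\,g^{-1}.$$

Fix $x=(a,b,w)$, let $P_x$ be the fibre of $F_g$ through it, and write $q=q(x)$. Consider the subspace
$$\Pi=\{(aq',bq',0): q'\in\mathbb H \text{ is orthogonal to } 1 \text{ and } q\}.$$
It lies in $P_x^\perp$, is preserved by $J_q$, and is tangent to the orbit $x\cdot S^3$. Differentiating $X$ gives
$$T=J_q+D,\qquad Dv=(a\,D_vq,\;b\,D_vq,\;0).$$
The image of $D$ lies in $\Pi$. Also, $D$ vanishes on $\Pi$, because $q$ is constant on the orbit.

Thus $T$ preserves $\Pi$, and agrees with $J_q$ both on $\Pi$ and on $P_x^\perp/\Pi$. The same then holds for $J_T$. So $D'=J_T-J_q$ satisfies $(D')^2=0$, and the equation $J_T^2=-I$ gives $J_qD'+D'J_q=0$. Hence
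$$(J_q+tD')^2=-I\qquad\text{for all } t.$$

The isometry in the statement pulls $J_q$ back to $J_0$. This proves Proposition 2.

# PROOF OF PROPOSITION 3

Let $h=f_1/f_2$ be nonzero and fixed by every $\psi^\ell$. Let $\mathfrak m$ be the maximal ideal of $\Lambda$, and put
$$D_i=(1+\xi_i)\,\partial/\partial\xi_i,\qquad c_i=f_2D_if_1-f_1D_if_2 .$$

If $q$ is a power of $p$, then $\psi^{1+q}\xi_i=\xi_i+(1+\xi_i)\xi_i^q$. Hence, for every $f\in\Lambda$,
$$\psi^{1+q}f\equiv f+\sum_i\xi_i^qD_if \pmod{\mathfrak m^{2q}}.$$
The equation $\psi^{1+q}h=h$ therefore implies $\sum_i\xi_i^qc_i\in\mathfrak m^{2q}$.

Suppose some $c_i$ is nonzero. Let $d$ be the least degree of a monomial occurring in any of them, and take $q>d$. In degree $q+d$, the monomials of $\xi_i^qc_i$ for different $i$ are distinct, so they cannot cancel. Since $q+d<2q$, this is a contradiction.

So all partial derivatives of $h$ vanish. The same holds for the power series $hf_2^p$, which is therefore a $p$-th power. Hence $h$ is a $p$-th power in the fraction field. Its $p$-th root is unique, and so is again fixed by every $\psi^\ell$.

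Repeating the argument, $h$ is a $q$-th power for every power $q$ of $p$. By unique factorization in $\Lambda$, both $h$ and these roots are units of $\Lambda$. Thus $h\in\mathbb F_p+\mathfrak m^q$ for every such $q$, and $h$ is constant. This proves Proposition 3.

# PROOF OF PROPOSITION 4

Here is the plan for $n\ge5$. We hold one fibre $P'$ fixed, and let $P$ leave it and return to it along a chain of four projective lines. Our family is twisted along just one of the four. A deformation to Hopf fibrations would attach a K-theory class to each intermediate vertex, and Proposition 3 lets us treat these classes as numbers. These numbers must start at zero and end at zero, and yet change exactly once.

## The torus.

Let $G=(S^1)^{2+r}$ act on $V$ by left multiplication:
$$(a,b,w)\mapsto(\lambda_0a,\ \lambda_1b,\ \mu_1w_1,\dots,\mu_rw_r).$$
This action commutes with $J_0$ and with $x\mapsto x\cdot q$. Its weights with respect to $J_0$ are
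$$\lambda_0,\ \lambda_0^{-1},\ \lambda_1,\ \lambda_1^{-1},\ \mu_1,\dots,\mu_r .$$

Let $Q_0$ and $Q_1$ be the copies of $\mathbb C$ in the first and second summands $\mathbb H$. If $n\ge5$, so that $r\geq 2$, let $R_1$ and $R_2$ be the first two coordinate axes of $\mathbb C^r$. These are $G$-invariant fibres of $H_0$, with weights $\lambda_0,\lambda_1,\mu_1,\mu_2$.

For a fibre $P$ of $H_0$, put
$$E_P=\mathrm{Hom}_{\mathbb R}(Q_0,P^\perp)=E_P^+\oplus E_P^-,$$
the sum of the complex linear and the conjugate linear maps. Give $E_P$ the complex structure coming from the domain $Q_0$.

Suppose that $P$ is orthogonal to the first summand of $V$. Then $E_P$ contains a copy of $\mathbb H$, consisting of the maps $c\mapsto(cq,0,0)$ for $q\in\mathbb H$, on which $G$ acts trivially. We write
$$E_P=\mathbb H\oplus\nu_P .$$
Here $1\in E_P^+$ and $j\in E_P^-$.

Let $U$ be the complex representation of $G$ with weights
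$$\lambda_0\lambda_1^{-1},\quad \lambda_0\lambda_1,\quad \mu_2\mu_1^{-1},\ \dots,\ \mu_r\mu_1^{-1}.$$
For $n=3$, only the first two occur.

## A system of congruences with no solution.

Let $\Lambda$ be the power series ring over $\mathbb F_p$ in the variables $\lambda_0-1$, $\lambda_1-1$, $\mu_1-1,\dots,\mu_r-1$. For a representation $W$ with weights $\chi$, put
$$e(W)=\prod(1-\chi),\qquad \rho^\ell(W)=\prod(1+\chi+\dots+\chi^{\ell-1}).$$
Then $\psi^\ell e(W)=\rho^\ell(W)e(W)$. If no weight of $W$ is trivial, then $e(W)\ne0$.

For $P=Q_1,R_1,R_2$, put $e_P=e(U\oplus\nu_P)$. Explicitly,
$$e_P=e(U)\,(1-\lambda_0^{-2})^2\prod_\chi(1-\chi\lambda_0^{-1})(1-\chi^{-1}\lambda_0^{-1}),$$
where $\chi$ runs over $\lambda_1,\lambda_1^{-1},\mu_1,\dots,\mu_r$, **with the weight of $P$ omitted**.

Let $\Lambda_N$ be the quotient of $\Lambda$ by the $(N+1)$-st powers of the variables.

**LEMMA 1.** Let $n\ge5$. For some $N$, there are no elements $d_{Q_1},d_{R_1},d_{R_2}$ of $\Lambda_N$ satisfying
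$$\psi^\ell d_P=\rho^\ell(U\oplus\nu_P)\,d_P\quad\text{for all }\ell\text{ and all three }P \tag{1}$$
and
$$\begin{aligned}
d_{R_1}&\equiv0 &&\pmod{\mu_1-\lambda_0},\\
d_{R_2}&\equiv0 &&\pmod{\mu_2-\lambda_0},\\
d_{Q_1}&\equiv d_{R_2} &&\pmod{\mu_2-\lambda_1},\\
d_{Q_1}&\equiv d_{R_1}+e_{Q_1} &&\pmod{\mu_1-\lambda_1}.
\end{aligned}\tag{2}$$

**Proof.** Suppose there is a solution for every $N$. Count the four multipliers in (2) among the unknowns. The solution sets then form an inverse system of nonempty finite sets, so there is a solution in $\Lambda$.

By (1), each ratio $d_P/e_P$ is fixed by every $\psi^\ell$. By Proposition 3, $d_P=c_Pe_P$ with $c_P\in\mathbb F_p$.

For $i=1,2$, setting $\mu_i=\lambda_0$ makes no factor of $e_{R_i}$ vanish, because the weight $\mu_i$ was omitted. Hence $c_{R_1}=c_{R_2}=0$.

Setting $\mu_i=\lambda_1$ makes no factor of $e_{Q_1}$ vanish. So the third congruence gives $c_{Q_1}=0$, while the fourth gives $c_{Q_1}=1$. This proves the lemma.

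Fix such an $N$. If $n=3$, choose $N$ instead so that $e_{Q_1}\ne0$ in $\Lambda_N$.

Let $B=(\mathbb{CP}^N)^{2+r}$, with its principal $G$-bundle $(S^{2N+1})^{2+r}$. Each representation of $G$ gives a vector bundle over $B$, which we denote by the same letter. We have
$$K^0(B)/p=\Lambda_N,$$
and $\psi^\ell$ is the Adams operation.

We use the standard properties of complex K-theory; see Atiyah [1967]. The Thom class $\tau_W$ of a complex bundle $W$ is multiplicative in $W$, restricts to $e(W)$ on the zero section, and satisfies $\psi^\ell\tau_W=\rho^\ell(W)\tau_W$.

## The family.

Write $Y^d=S^{d-1}\cup_pe^d$ for the Moore space. We need two results of Adams [1966, Theorem 1.7 and §12].

• An element of order $p$ in $\pi_{2p}(S^3)$ has nonzero complex $e$-invariant. Consequently its extension $Y^{2p+1}\to S^3$ is nonzero on $K^1$.

• For large $d$ there is a map $Y^{d+2p-2}\to Y^d$ inducing an isomorphism in K-theory. By the Freudenthal theorem it exists for all $d\ge2p+1$.

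Composing these, we get a map $Y^{2k+3}\to S^3$ which is nonzero on $K^1$, for every positive multiple $k$ of $p-1$.

Let $Y_0$ be $Y^2$ with its base point removed. We represent this map by
$$\alpha:\mathbb C^k\times\mathbb R\times Y_0\to S^3,$$
equal to $1$ outside a compact set. After convolving in $\mathbb C^k\times \mathbb R$ and renormalizing, we may assume that $\alpha$ is smooth in those variables, with all derivatives jointly continuous.

Take $k$ large enough that $U\oplus U'\cong B\times\mathbb C^k$ for some complex bundle $U'$.

**Suppose $n\ge5$.** Let $Z\to B$ be the fibrewise one-point compactification of $U'\times Y_0$, and let $B\subset Z$ be the section at infinity. Where $b\neq0$ and $w_1\ne0$, put
$$\gamma(x)=(ab^{-1},\,w_2/w_1,\dots,w_r/w_1)\in U,\qquad \eta(x)=\log\frac{|w_1|}{|b|}.$$
Both are unchanged by $(a,b,w)\mapsto(aq,bq,e^{i\theta}w)$. Moreover $\gamma$ is $G$-equivariant and $\eta$ is $G$-invariant, so both make sense in the fibres of the bundle $V$.

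For $z=(u',y)$, and for $x$ in the unit sphere of the corresponding fibre of $V$, define
$$g_z(x)=\alpha\big(\gamma(x)\oplus u',\ \eta(x),\ y\big).$$
Put $g_z(x)=1$ if $b=0$, if $w_1=0$, or if $z\in B$.

Since $\alpha$ has compact support, $g_z(x)\neq1$ forces $|b|$ and $|w_1|$ to exceed a fixed positive number. So $g_z$ is smooth and invariant, and depends continuously on $z\in Z$. Our family is
$$z\mapsto F_{g_z}.$$

**Suppose $n=3$.** Use the same formula, with $\gamma(x)=ab^{-1}$ and with $\eta$ as an additional parameter. Thus $Z$ is the fibrewise compactification of $U'\times\mathbb R\times Y_0$.

In both cases the family equals $H_0$ over $B$. The fibre of $Z$ is a mod $p$ Moore space, so assertion (1) of the proposition holds with $C_0=\dim_{\mathbb R}U+\dim B+3$.

## The degree of a loop of sections.

Let $X$ be either $B$ or a circle bundle over $B$, and let $Z_X$ be the pullback to $X$ of the fibrewise compactification of $U'\times Y_0$. Let $E$ be a Hermitian vector bundle over $X$ with a unit section $\sigma$.

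Call a nonzero vector of $E$ ***bad*** if it is a negative real multiple of $\sigma$. A ***loop*** is a nowhere zero section of the pullback of $E$ to $Z_X\times I$, with $I$ a compact interval, which is never bad at the ends of $I$ or over the section at infinity.

Write $E=\mathbb C\sigma\oplus E'$. Stereographic projection identifies the unit sphere bundle of $E$, with $\sigma$ removed, with $\mathbb R\oplus E'$. It sends $-\sigma$ to the zero section. The bad points of a loop form a compact set which avoids infinity and the ends of $I$. So the loop pulls the Thom class of $\mathbb R\oplus E'$ back to a compactly supported class in
$$K^1_c(U'_X\times Y_0\times\operatorname{int}I).$$
The Thom isomorphism identifies this group with
$$h(X)=K^0_c(X\times Y_0).$$
We call the resulting element the ***degree*** of the loop. Since $K_c^0(Y_0)=\mathbb Z/p$, we may identify $h(B)$ with $\Lambda_N$.

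The degree is homotopy invariant and additive under concatenation. It is natural under pullback and under isomorphisms of $(E,\sigma)$. It vanishes on a loop with no bad points.

**LEMMA 2.** Take $X=B$, $E=E_P=\mathbb H\oplus\nu_P$ and $\sigma=j$, where $P$ is $Q_1$, $R_1$ or $R_2$.

**(i)** The degree $d_P$ of any loop satisfies equation (1).

**(ii)** The ***standard loop***
$$(u',y,\eta)\mapsto\alpha(0\oplus u',\eta,y)\in S^3\subset\mathbb H,\qquad -\infty\le\eta\le\infty,$$
has degree $\kappa\,e_P$, with $\kappa$ a nonzero element of $\mathbb F_p$.

**Proof.** (i) The groups to which we pull back are killed by $p$, and $\ell\equiv1$ modulo $p$. So the powers of $\ell$ contributed by trivial bundles and by $K^0_c(Y_0)$ can be ignored. Since $E'=\mathbb C\oplus\nu_P$, applying $\psi^\ell$ to the pulled back Thom class gives
$$\psi^\ell(d_P)\,\rho^\ell(U')=\rho^\ell(\nu_P)\,d_P .$$
Now multiply by $\rho^\ell(U)$, and use $\rho^\ell(U)\rho^\ell(U')=\ell^k\equiv1$.

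(ii) The Thom class of $\mathbb R\oplus\mathbb C\oplus\nu_P$ restricts on $S^3$ to $e(\nu_P)$ times a generator of $K^1(S^3)$. By our choice of $\alpha$, this generator pulls back to $\kappa\ne0$ times the Thom class of $\mathbb C^k\oplus\mathbb R$. Finally, $\tau_{\mathbb C^k}=\tau_U\tau_{U'}$ restricts on $0\oplus U'$ to $e(U)\tau_{U'}$. This proves the lemma.

## What a deformation to Hopf fibrations would provide.

Suppose that $F_{z,t}$, for $0\le t\le1$, deforms our family, relative to $B$, to a family of Hopf fibrations.

The base spaces form a fibre bundle over $Z\times[0,1]$. So there are homeomorphisms
$$P\mapsto P_{z,t}$$
from the base of $H_0$ to the base of $F_{z,t}$, continuous in $(z,t)$, with $P_{z,0}=P\cdot g_z(P)^{-1}$. Since $g_z=1$ near $Q_0$, we have $(Q_0)_{z,0}=Q_0$.

For $P\ne Q_0$, consider the nonzero projection
$$\zeta:(Q_0)_{z,t}\to(P_{z,t})^\perp .$$
The space of real linear maps between these two spaces splits into its complex linear and conjugate linear parts. As $(P,z,t)$ varies, these parts form two complex vector bundles.

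Extend the time interval to $[-1,1]$. For $t\le0$ keep the fibration and the fibres fixed, and move the complex structure on $(P_{z,0})^\perp$ along the segment of Proposition 2. At $t=-1$, the isometry $x\mapsto x\cdot g_z(P)$ identifies our two bundles with $E^+$ and $E^-$. Extend each of these identifications over the whole time interval.

In this way $\zeta$ becomes a continuous, nowhere zero section $\zeta(P,z,t)\in E_P$. It has the following properties.

**(S1)** At $t=-1$, it is the map $c\mapsto c\cdot g_z(P)$ followed by projection to $P^\perp$. In particular, it lies in $E_P^+$ whenever $g_z(P)=1$.

**(S2)** It lies in $E_P^+$ when $t=1$ and when $z\in B$.

**(S3)** For $P\ne Q_0$ in a sufficiently small ball about $Q_0$, it never lies in $E_P^-$.

Property (S1) holds by construction. Properties (S2) and (S3) follow from Proposition 1 and the compactness of $Z\times[0,1]$. For (S3) with $t\le0$, note that $F_{g_z}$ agrees with $H_0$ near $Q_0$.

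## The contradiction for $n=3$.

Take $P=Q_1$. For each $t$, the section $\zeta(Q_1,\cdot\,,t)$ is a loop in the variable $\eta$, by (S2).

Since $\gamma$ vanishes on $Q_1$, property (S1) says that at $t=-1$ this is the standard loop, of degree $\kappa e_{Q_1}\ne0$. At $t=1$ it has no bad points, by (S2), and so has degree zero. This is a contradiction.

## The contradiction for $n\ge5$.

In the base $\mathbb{CP}^n$ of $H_0$, take the four projective lines
$$Q_0R_1,\qquad R_1Q_1,\qquad Q_1R_2,\qquad R_2Q_0 .$$
From the first and the last, remove a round open disk about $Q_0$, so small that (S3) holds on its boundary. Call the four resulting pieces ***edges***.

Every fibre $P$ on these edges is orthogonal to the plane $\mathbb Cj$ in the first summand of $V$. So the map $c\mapsto(cj,0,0)$ defines a $G$-invariant section $\sigma$ of $E^-$ over all four edges. We scale the metric so that it has length one. Every bad vector lies in $E^-$.

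On three of the edges, one of $b$ and $w_1$ vanishes identically, and hence $g_z=1$. The exception is $R_1Q_1$. On its interior $\gamma=0$, while $\eta$ runs from $-\infty$ at $Q_1$ to $+\infty$ at $R_1$.

At each of the vertices $P=Q_1,R_1,R_2$ we have $g_z(P)=1$. By (S1) and (S2), the section $\zeta(P,\cdot\,,\cdot)$ is a loop in the variable $t$. Let $d_P\in\Lambda_N$ be its degree. By Lemma 2(i), these degrees satisfy (1).

Now consider an edge whose line joins fibres of weights $\chi$ and $\chi'$. It is swept out by an interval of circles of latitude, on which $G$ acts through $\chi/\chi'$. Let $X\to B$ be the circle bundle of this character, and let $s\in[0,1]$ be the latitude.

Pull $(E,\sigma)$ back to $X\times[0,1]$ and trivialize it in the $s$ direction. On $R_1Q_1$, do so while keeping the summand $\mathbb H$ fixed. Then $\zeta$ is a nowhere zero section over the product of $Z_X$ with the $(s,t)$-rectangle. It is never bad at the corners or over the section at infinity.

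Each side of the rectangle is therefore a loop, and the signed sum of the four degrees is zero in $h(X)$. They are as follows.

• The side $t=1$ has degree zero, by (S2).

• A side at the boundary of a removed disk has degree zero, by (S3).

• A side at a vertex $P$ has as its degree the pullback of $d_P$.

• The side $t=-1$ has degree zero on the three untwisted edges, by (S1).

• On $R_1Q_1$, the side $t=-1$ is the pullback of the standard loop in $E_{Q_1}$, again by (S1). By Lemma 2(ii), its degree is the pullback of $\pm\kappa e_{Q_1}$.

By the Gysin sequence, the kernel of $h(B)\to h(X)$ consists of the multiples of $\chi-\chi'$. So the four edges give the four congruences (2), with $\pm\kappa e_{Q_1}$ in place of $e_{Q_1}$. Dividing the $d_P$ by $\pm\kappa$ gives a solution of (1) and (2), contrary to Lemma 1.

This proves Proposition 4.

# PROOF OF THEOREM A

Apply Proposition 4 with $p=3$, and with $k$ so large that the cells of $(Z,B)$ have dimension at least three.

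Suppose that $\pi_i(\mathcal F_n,\mathcal H_n)=0$ for all $i\ge3$. The bundle of pairs $(\mathcal F_n,\mathcal H_n)$ is trivial over each cell. So we could push the family into the Hopf fibrations one cell at a time, relative to $B$, which Proposition 4 forbids.

Hence $\pi_i(\mathcal F_n,\mathcal H_n)\ne0$ for some $i\ge3$, and there is no deformation retraction. The base point is immaterial, since $O(2n+2)$ acts transitively on $\mathcal H_n$.

For the second assertion, fix a point of $S^{2n+1}$, and let $P$ be the fibre of $F$ through it. Make $J_P$ orthogonal by (c), and extend it by rotation through $90^\circ$ in $P$. This defines a retraction $\mathcal F_n\to\mathcal H_n$. Therefore
$$\pi_i(\mathcal F_n)\cong\pi_i(\mathcal H_n)\oplus\pi_i(\mathcal F_n,\mathcal H_n).$$
The abelian group $\pi_i(\mathcal H_n)$ is finitely generated, so it is not isomorphic to its direct sum with a nonzero group. Thus $\mathcal F_n$ and $\mathcal H_n$ are not homotopy equivalent, and Theorem A follows.

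# PROOF OF THEOREM B

Let $k$ be a large multiple of $p-1$, and take the family of Proposition 4. The space $Z$ is simply connected. The obstructions to deforming the family into the Hopf fibrations, relative to $B$, lie in the groups
$$H^i\big(Z,B;\ \pi_i(\mathcal F_n,\mathcal H_n)\big),\qquad |i-2k|\le C_0 .$$

Since $H_*(Z,B)$ is a finite $p$-group, such a group vanishes whenever multiplication by $p$ is bijective on its coefficients. They cannot all vanish. So multiplication by $p$ fails to be bijective on $\pi_i(\mathcal F_n,\mathcal H_n)$ for some $i$ within $C_0$ of $2k$.

The constant $C_0$ is independent of $k$, and $2k$ runs through all large multiples of $2(p-1)$. The degrees found in this way therefore form an infinite set with bounded gaps, which is the assertion of Theorem B.

**Remark.** The two remaining spheres need a different construction. For $S^5$, there is no room for $\mathbb H\oplus\mathbb H$. For $S^9$, an invariant map is a function on the cone over $S^4$, so the maps $g$ can all be contracted to constants, and the $F_g$ deform to Hopf fibrations.
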